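# Global solutions and scattering for the two-dimensional ion Euler–Poisson system without spatial localization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that small irrotational perturbations of the constant state of the ion Euler–Poisson system on $\mathbb R^2$ are global and scatter, with no assumption of spatial localization. The data need only be small in a Sobolev space, with one angular derivative and a logarithmic condition at zero frequency. For radial data, ten derivatives suffice. The pressure law is arbitrary, subject to $p'(1)>0$. The best previous result, due to Cui, treats the isothermal law and requires a spatially weighted norm, $10^{25}$ derivatives and $10^{23}$ rotations.

## 1. Introduction

We consider on $\mathbb R^2$ the system
$$
\partial_tn+\operatorname{div}(nv)=0,\qquad \partial_tv+v\cdot\nabla v+\frac{\nabla p(n)}n=-\nabla\phi,\qquad \Delta\phi=e^\phi-n, \tag{1.1}
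$$
with $\operatorname{curl}v=0$. The pressure $p$ is smooth near $1$, and $\kappa=p'(1)>0$. Put $\rho=n-1$, $D=-i\nabla$, and
$$
S=(1-\Delta)^{-1},\quad q=\sqrt{\kappa+S},\quad \Lambda=|D|q,\quad w=|D|^{-1}\operatorname{div}v,\quad \mathcal U=q\rho+iw .
$$
The linearized system is $\partial_t\mathcal U=i\Lambda\mathcal U$.

On scalars let $\Omega=x_1\partial_2-x_2\partial_1$. On vector fields let $\Omega v=(x_1\partial_2-x_2\partial_1)v-(-v_2,v_1)$. Then $\Omega$ commutes with $\nabla$, $\operatorname{div}$ and radial Fourier multipliers, and it annihilates radial flows.

### Previous results

Guo and Pausader [5] constructed global small irrotational solutions in three dimensions. The pressureless three-dimensional problem is treated in [2], and the two-dimensional electron system in [12, 17].

For (1.1) in two dimensions, the best result known to me is due to Cui [1]. Let $p(n)=n$, $U=i|D|^{-1}\mathcal U$, $\delta=10^{-5}$, $N_0=10^{25}$, $N_1=10^{23}$ and $N_2=6\cdot10^{22}$. Cui proves global existence, uniform bounds and scattering in $Z$ when
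$$
\|(|D|^\delta+|D|^{N_0})U_0\|_2+\||D|^\delta\Omega^{N_1}U_0\|_2+\max_{a\le N_2}\|\Omega^aU_0\|_Z \tag{1.2}
$$
is small. At frequencies of size one, $Z$ is an $L^2$-based norm with spatial weight $\langle x\rangle^{1-20\delta}$.

Global results for nonlocalized data in two-dimensional quasilinear problems are recent. They include cubic Schrödinger flows [11] and gravity water waves [10], the latter following work of Zheng [21]. In those problems the dispersion relation has a nondegenerate Hessian. Here the radial profile of $\Lambda$ has an inflection point and is asymptotically linear at both zero and infinity.

### The result

For $x>0$ write $x_-=\min(x,1)$ and $x_+=\max(x,1)$. Fix one of the low-frequency weights
$$
\varpi(x)=x_-^{-\sigma}\quad(0<\sigma<1),\qquad\text{or}\qquad \varpi(x)=\log^{\sigma}(e/x_-)\quad(\sigma>1).
$$
Fix integers $N,K$ with
$$
K\ge0,\qquad N\ge K+6,\qquad N+K\ge14 ,
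$$
for example $(N,K)=(14,0)$ or $(10,4)$. Define
$$
\|f\|_{\mathcal E}=\|\varpi(|D|)f\|_{H^N}+\|\varpi(|D|)\Omega f\|_{H^K}.
$$
For irrotational $v$ we have $\|\mathcal U\|_{\mathcal E}\approx\|(\rho,v)\|_{\mathcal E}$.

**Theorem.** *There are $\bar\varepsilon,C>0$, depending only on $p,N,K,\varpi$, with the following property. Suppose that $\operatorname{curl}v_0=0$ and $\varepsilon_0:=\|(\rho_0,v_0)\|_{\mathcal E}\le\bar\varepsilon$. Then (1.1) has a unique global solution $(\rho,v)\in C([0,\infty);H^N)$ with $\phi(t)\in H^{N+2}$, and*
$$
\sup_{t\ge0}\|(\rho,v)(t)\|_{\mathcal E}+\|(\rho,v)\|_{L^2([0,\infty);W^{5,\infty})}\le C\varepsilon_0 .
$$
*The solution scatters in the norm of the data: there is $\mathcal U_+\in\mathcal E$ such that*
$$
\lim_{t\to\infty}\|e^{-it\Lambda}\mathcal U(t)-\mathcal U_+\|_{\mathcal E}=0 .
$$

This improves on [1] in four ways.

1. **The weighted norm is removed.** The norm $\mathcal E$ is invariant under the linear flow. It therefore admits waves converging from arbitrarily far away, with a smallness threshold independent of the distance.
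2. **The low-frequency condition is within a logarithm of finite energy.** Condition (1.2) requires $(\rho_0,v_0)\in\dot H^{-1+\delta}$. For example, take $\rho_0=c\langle x\rangle^{-1-\theta}$ and $v_0=0$, with $c$ small. Our theorem allows every $\theta>0$, which is exactly the range in which $\rho_0\in L^2$. Condition (1.2) requires $\theta>1-10^{-5}$.
3. **The regularity is much lower.** Fourteen derivatives and one rotation replace $10^{25}$ and $10^{23}$. In particular, all radial data that are small in $H^{10}\cap L^r$, for some fixed $1<r<2$, give global scattering solutions.
4. **The pressure law is general.**

All sufficiently small data in the sense of (1.2) are covered. Take $\varpi(x)=x_-^{\delta-1}$, $N=N_0-1$ and $K=0$. Then use $\|\Omega^af\|_2\le\|\Omega^{N_1}f\|_2$ for $a=1,2$, together with $\||D|\Omega U\|_2^2\le\||D|^{2-\delta}U\|_2\||D|^\delta\Omega^2U\|_2$.

We do not reprove the $Z$-norm and higher rotation bounds of [1]. For our data those norms are in general infinite.

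### Method

Pointwise decay is replaced by an angularly averaged $L^2_tL^\infty_x$ estimate, of the type proved by Tao [20] for the Schrödinger equation. We prove it across the inflection point and with no loss of angular derivatives. The proof uses Bessel's equation and a polynomial sublevel bound.

Quadratic interactions are treated by a modulation decomposition in the space $U^2$ of Koch and Tataru [15], as in the work of Hadac, Herr and Koch on KP-II [8]. The resulting loss of derivatives is limited by a frequency-dependent subdivision of time, in the spirit of [16]. The estimates are then closed by a normal form correction of the energy [9, 19].

The combination of normal forms with radial or angular Strichartz estimates comes from work on semilinear problems [3, 6, 7]. Quartic energy estimates were combined with $L^2_tL^\infty_x$ bounds in [21].

### Notation

Constants may depend on $p,N,K,\varpi$, but not on time. We write $\|\cdot\|$ for the $L^2(\mathbb R^2)$ norm, $f^+=f$ and $f^-=\bar f$.

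The numbers $\lambda,\mu,\nu$ range over $2^{\mathbb Z}$. A function *has frequency $\lambda$* if its Fourier transform is supported in $\lambda/2\le|\xi|\le2\lambda$. Let $f_\lambda=P_\lambda f=\psi(D/\lambda)f$ be a Littlewood–Paley decomposition into such functions, with $\psi$ real and radial. Set
$$
s_0=N,\quad s_1=K,\quad s_*=\tfrac{N+K}2,\quad k=\max(5,K+1),\quad \alpha=\tfrac{11}{10},\quad \lambda_0=2^{10}.
$$
Our assumptions give $s_*\ge k+2$. For a sequence $(a_\lambda)$ and $j=0,1$, put
$$
|a_\lambda|_j=\|\varpi(\lambda)\lambda_+^{s_j}a_\lambda\|_{\ell^2_\lambda}.
$$
Let $L(\lambda)=\log^{1/2}(e/\lambda_-)$. Both kinds of weight satisfy, for some $c_0\in(0,1)$,
$$
\sum_{\lambda\le1}\frac{L(\lambda)^2}{\varpi(\lambda)^2}<\infty,\qquad \frac{\lambda_-L(\lambda)\varpi(\lambda)}{\nu_-L(\nu)\varpi(\nu)}\lesssim\Big(\frac{\lambda_-}{\nu_-}\Big)^{c_0}\quad(\lambda\lesssim\nu). \tag{1.3}
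$$
In particular, $\lambda_-\varpi(\lambda)\lesssim1$.

## 2. The linear flow

Write $\Lambda(\xi)=\omega(|\xi|)$, where $\omega(x)=xq(x)$. The function $q\approx1$ is a decreasing symbol of order zero, and
$$
\omega'(x)=\frac{\kappa+(1+x^2)^{-2}}{q(x)}\approx1. \tag{2.1}
$$
The first lemma is a weak form of the resonance bound in [5].

**Lemma 1.** *Suppose $\xi_1+\xi_2+\xi_3=0$, and let $a\le b\le c$ be the lengths of these vectors. For all choices of signs,*
$$
|\pm\Lambda(\xi_1)\pm\Lambda(\xi_2)\pm\Lambda(\xi_3)|\gtrsim a\,a_+^{-2}c_-^2 .
$$

*Proof.* Since $\omega$ increases and $c\le a+b$, the left side is at least
$$
\omega(a)+\omega(b)-\omega(a+b)\ge a\big(q(a)-q(a+b)\big)\gtrsim\frac{ab^2}{(1+a^2)(1+b^2)}.
$$
Finally, $b\ge c/2$. ∎

Put $[f](r)=\big(\int_0^{2\pi}|f(re^{i\theta})|^2d\theta\big)^{1/2}$.

**Lemma 2.** *If $f$ has frequency $\lambda$ and $R\ge1/\lambda$, then*
$$
[f](r)\lesssim(\lambda/r)^{1/2}\|f\|, \tag{2.2}
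$$
$$
\int_{\mathbb R}\int_0^R[e^{it\Lambda}f](r)^2\,dr\,dt\lesssim\log(2+\lambda R)\|f\|^2, \tag{2.3}
$$
$$
\Big\|\sup_{r\ge R}[e^{it\Lambda}f](r)\Big\|_{L^2_t}\lesssim\lambda^{1/2}(\lambda_+/\lambda_-)^{1/6}(\lambda R)^{-1/360}\|f\|, \tag{2.4}
$$
$$
\Big\|\sup_{r>0}[e^{it\Lambda}f](r)\Big\|_{L^2_t}\lesssim\lambda^{1/2}\log^{1/2}(e\lambda_+/\lambda_-)\|f\|. \tag{2.5}
$$

Here (2.2) is the radial Sobolev inequality, and (2.3) is an estimate of Keel–Smith–Sogge type [14]. The main point is (2.4).

*Proof.* Integrating $\partial_r[f]^2$ from $r$ to $\infty$ gives $r[f](r)^2\le2\|f\|\|\nabla f\|$. This proves (2.2).

*Step 1: Bessel functions.* For $m\in\mathbb Z$ let $J_m(x)=\frac1{2\pi}\int_{-\pi}^{\pi}e^{i(x\sin\theta-m\theta)}d\theta$. Then $|J_m|\le1$ and, uniformly in $m$,
$$
|J_m(x)|\lesssim x^{-1/2}\Big(1+\big|1-|m|/x\big|^{-1/4}\Big)\qquad(x>0). \tag{2.6}
$$
To see this, let $\delta^2=\frac12\min(1,|1-|m|/x|)$. Where $|\sin\theta|\ge\delta$, van der Corput's second derivative test gives $(x\delta)^{-1/2}$. Elsewhere, the first derivative of the phase is piecewise monotone and has modulus at least $x\delta^2$. That region contributes $O(\min(\delta,(x\delta^2)^{-1}))=O((x\delta)^{-1/2})$.

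If $\hat f(se^{i\theta})=\sum_m f_m(s)e^{im\theta}$, then
$$
[e^{it\Lambda}f](r)^2=c\sum_m\Big|\int e^{it\omega(s)}J_m(rs)f_m(s)\,s\,ds\Big|^2. \tag{2.7}
$$
By (2.6), $\int_0^{x}J_m^2\lesssim\log(2+x)$. Plancherel's theorem in $t$ and (2.1) now give (2.3).

*Step 2: reduction of (2.4) to a kernel bound.* Let $\omega_\lambda(s)=sq(\lambda s)$. On $[1/4,4]$ we have $\omega_\lambda'\approx1$, and each derivative of $\omega_\lambda$ is bounded uniformly in $\lambda$. Choose a real $\varphi\in C_c^\infty(1/4,4)$ equal to $1$ on $[1/2,2]$.

In (2.7), rescale, treat each $m$ separately, and split the range of $r$ dyadically. It then suffices to show that, for $R\ge1$ and every measurable $r(t)\in[R,2R]$, the operator
$$
g\mapsto\int e^{it\omega_\lambda(s)}J_m(r(t)s)\varphi(s)g(s)\,ds
$$
has $L^2_s\to L^2_t$ norm $\lesssim(\lambda_+/\lambda_-)^{1/6}R^{-1/360}$. By the $TT^*$ argument and Schur's test, this follows from
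$$
\int_{\mathbb R}\sup_{r,r'\in[R,2R]}|\mathcal K|\,dt\lesssim(\lambda_+/\lambda_-)^{1/3}R^{-1/180},\qquad 
\mathcal K=\int e^{it\omega_\lambda(s)}J_m(rs)J_m(r's)\varphi^2\,ds. \tag{2.8}
$$

Suppose first that $|t|\ge C_0R$, with $C_0$ large. Inserting the integral formula for both Bessel functions and integrating by parts twice in $s$ gives $|\mathcal K|\lesssim t^{-2}$. Next, if $|m|\ge16R$, one integration by parts in $\theta$ gives $|J_m(rs)|\lesssim R^{-1}$, so $|\mathcal K|\lesssim R^{-2}$.

These cases contribute $O(R^{-1})$ to (2.8). We may therefore assume that $|m|\le16R$ and $\tau=t/R$ satisfies $0<|\tau|\le C_0$.

*Step 3: a first-order system.* Put
$$
a_r=\frac{r^2s^2-m^2}{R^2},\qquad 
\mathbf v_r=\begin{pmatrix}J_m(rs)\\ R^{-1}rsJ_m'(rs)\end{pmatrix},\qquad 
\mathbf A_r=\begin{pmatrix}0&1\\-a_r&0\end{pmatrix}.
$$
Bessel's equation says $s\partial_s\mathbf v_r=R\mathbf A_r\mathbf v_r$. Hence $\mathbf V=e^{it\omega_\lambda}\mathbf v_r\otimes\mathbf v_{r'}$ satisfies
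$$
s\partial_s\mathbf V=R\mathbf M\mathbf V,\qquad \mathbf M=i\tau s\omega_\lambda' I+\mathbf A_r\otimes I+I\otimes\mathbf A_{r'}.
$$
Both $\mathbf M$ and $\partial_s\mathbf M$ are uniformly bounded.

By (2.6) and $2J_m'=J_{m-1}-J_{m+1}$, we have $\|\mathbf v_r\|_{L^3(1/4,4)}\lesssim R^{-1/2}$. Thus, for measurable $\Sigma\subset[1/4,4]$,
$$
\int_\Sigma|\mathbf V|\,ds\lesssim R^{-1}|\Sigma|^{1/3}. \tag{2.9}
$$
The eigenvalues of $\mathbf M$ are $i(\tau s\omega'_\lambda\pm\sqrt{a_r}\pm\sqrt{a_{r'}})$. Its determinant is therefore the real number
$$
\det\mathbf M=(\tau s\omega_\lambda')^4-2(\tau s\omega_\lambda')^2(a_r+a_{r'})+(a_r-a_{r'})^2.
$$

*Step 4: the determinant is rarely small.* Put $Z=1+\lambda^2s^2$. By (2.1),
$$
(\omega_\lambda')^2=\frac{(\kappa Z^2+1)^2}{Z^3(\kappa Z+1)}.
$$
So $\mathcal P(s)=Z^6(\kappa Z+1)^2\det\mathbf M$ is a polynomial in $s$ of degree at most $20$. At $s=i/\lambda$ we have $Z=0$, and hence $\mathcal P(i/\lambda)=\tau^4\lambda^{-4}$.

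For $0<\delta\le1$ let $\Sigma=\{s\in[1/4,4]:|\det\mathbf M|\le2\delta\}$. On $\Sigma$ we have $|\mathcal P|\lesssim\lambda_+^{16}\delta$. If $|\Sigma|>0$, choose $21$ points of $\Sigma$ at mutual distances at least $|\Sigma|/50$. Lagrange interpolation at these points, evaluated at $i/\lambda$, gives
$$
\tau^4\lambda^{-4}\lesssim\lambda_-^{-20}|\Sigma|^{-20}\lambda_+^{16}\delta .
$$
Hence $|\Sigma|\lesssim(\lambda_+/\lambda_-)(\delta/\tau^4)^{1/20}$.

The kernel $\mathcal K$ is the first component of $\int\varphi^2\mathbf V\,ds$. Split this integral with a smooth cutoff in $\det\mathbf M/\delta$, so that one part is supported in $\Sigma$ and the other in $\{|\det\mathbf M|\ge\delta\}$. In the second part, write $\mathbf V=R^{-1}s\mathbf M^{-1}\partial_s\mathbf V$ and integrate by parts. The derivative of the coefficient is $O(R^{-1}\delta^{-2})$. By (2.9),
$$
|\mathcal K|\lesssim R^{-1}\big(|\Sigma|^{1/3}+R^{-1}\delta^{-2}\big).
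$$
Taking $\delta=R^{-1/3}$ gives
$$
|\mathcal K|\lesssim R^{-1}\Big((\lambda_+/\lambda_-)^{1/3}R^{-1/180}|\tau|^{-1/15}+R^{-1/3}\Big).
$$
Integration over $|t|\le C_0R$ proves (2.8), and so (2.4).

*Step 5: proof of (2.5).* The Sobolev inequality on intervals of length $1/\lambda$ gives
$$
\sup_{r\le R}[g](r)^2\lesssim\int_0^R\big(\lambda[g]^2+\lambda^{-1}[\nabla g]^2\big)\,dr .
$$
Take $\lambda R=(\lambda_+/\lambda_-)^{60}$. Use (2.3), applied to $f$ and $\nabla f$, for $r\le R$, and use (2.4) for $r\ge R$. ∎

The next lemma gains the square root of the lowest of three frequencies, whichever factor carries it.

**Lemma 3.** *Let $\ell$ and $h$ be the smallest and largest of three dyadic numbers $\lambda_1,\lambda_2,\lambda_3$. There is a continuous seminorm $Y$ on functions of frequency $\lambda_1$ such that, for all $f_i$ of frequency $\lambda_i$,*
$$
\int_0^\infty[f_1][f_2][f_3]\,r\,dr\lesssim\ell^{1/2}Y(f_1)\|f_2\|\|f_3\|,\qquad 
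\|Y(e^{it\Lambda}f_1)\|_{L^2_t}\lesssim h_+^{1/10}L(\ell)\|f_1\|.
$$

*Proof.* If $\lambda_1=\ell$, take $Y(f)=\ell^{-1/2}\sup_r[f](r)$ and use (2.5). Otherwise let $\lambda_1R=(h_+/\ell_-)^{240}$ and
$$
Y(f)=\Big(\int_0^R[f]^2dr\Big)^{1/2}+\ell^{-1/2}\sup_{r\ge R}[f](r).
$$
On $r\le R$, apply (2.2) to the factor of frequency $\ell$. The first inequality then follows from Cauchy–Schwarz on both regions. The second follows from (2.3) and (2.4). ∎

## 3. The space $U^2$

An *atom* is a step function $\sum_i1_{[t_{i-1},t_i)}(t)f_i$ with finitely many bounded steps and $\sum_i\|f_i\|^2\le1$. The norm $\|f\|_{U^2}$ is the infimum of $\sum|c_m|$ over all representations $f=\sum c_ma_m$ with atoms $a_m$. Put
$$
\|g\|_X=\|e^{-it\Lambda}g\|_{U^2}.
$$
Functions on $[0,T)$ are extended by zero.

The following facts are checked on atoms.

* The $U^2$ norm is invariant under translations and dilations of time. It does not increase under multiplication by $1_{[a,b)}$ or under a contraction of $L^2$.
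* For every increasing sequence $(t_i)$ and every $\tau$,
$$
\sup_t\|f(t)\|\le\|f\|_{U^2},\qquad \sum_i\|f(t_{i+1})-f(t_i)\|^2\le4\|f\|_{U^2}^2,\qquad \|f(\cdot-\tau)-f\|_{L^2L^2}\le2|\tau|^{1/2}\|f\|_{U^2}. \tag{3.1}
$$
* (*Transfer.*) Suppose a continuous seminorm $Y$ satisfies $\|Y(e^{it\Lambda}f)\|_{L^2_t}\le C\|f\|$ at frequency $\lambda$. Then $\|Y(g)\|_{L^2_t}\le C\|g\|_X$ for $g$ of frequency $\lambda$.

Fix a Schwartz function $\vartheta$ on $\mathbb R$ with integral $1$ and Fourier support in $[-1/4,1/4]$. Given $M>0$, set
$$
g^\flat(t)=\int M\vartheta(M\tau)e^{i\tau\Lambda}g(t-\tau)\,d\tau,\qquad g^\sharp=g-g^\flat .
$$
The time Fourier transform of $e^{-it\Lambda}g^\flat$ is supported in $[-M/4,M/4]$. The facts above and Minkowski's inequality give
$$
\|g^\sharp\|_{L^2L^2}\lesssim M^{-1/2}\|g\|_X,\qquad \|g^\flat\|_{L^\infty L^2}\lesssim\|g\|_{L^\infty L^2},\qquad \|Y(g^\flat)\|_{L^2_t}\lesssim C\|g\|_X. \tag{3.2}
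$$

**Lemma 4.**

(a) *If $f$ is absolutely continuous on each interval $I=[a,b)$ of a finite partition of $[0,T)$, then*
$$
\|f\|_{U^2}^2\lesssim\sum_Ic_I^2,\qquad c_I=\inf_I\|f\|+\|f'\|_{L^1(I;L^2)}.
$$

(b) *If $H\in L^2(\mathbb R;L^2)$ has time Fourier support in $\{|\tau|\ge M/2\}$, then $H$ has a primitive $B$ with $\|1_{[0,T)}B\|_{U^2}\lesssim M^{-1/2}\|H\|_{L^2L^2}$ for all $T$.*

(c) *If $f=g+B$ on $[0,T)$ with $g$ absolutely continuous, then for every integer $J\ge1$,*
$$
\|f\|_{U^2}\lesssim J^{1/2}\sup_t\|f(t)\|+J^{-1/2}\|g'\|_{L^1L^2}+\|B\|_{U^2}.
$$

*Proof.* (a) By repeated bisection, divide each $I$ into $2^m$ pieces carrying equal shares of $\int_I\|f'\|$. Let $f_m$ be the step function obtained by sampling $f$ at the left endpoints. Then $\|f_0\|_{U^2}^2\le\sum c_I^2$. On $I$, the function $f_{m+1}-f_m$ has at most $2^{m+1}$ steps, each of norm at most $2^{-m}c_I$. Hence $\|f_{m+1}-f_m\|_{U^2}^2\le2^{1-m}\sum c_I^2$. Since $f_m\to f$ uniformly, summation in $m$ proves (a).

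(b) Define $B$ by dividing the time Fourier transform of $H$ by $i\tau$. Then $\|B\|_{L^2L^2}\le2M^{-1}\|H\|_{L^2L^2}$. Cover $[0,T)$ by intervals of length $1/M$ and apply (a), using
$$
c_I\le M^{1/2}\|B\|_{L^2(I;L^2)}+M^{-1/2}\|H\|_{L^2(I;L^2)}.
$$

(c) Divide $[0,T)$ into $J$ intervals carrying equal shares of $\int\|g'\|$. Let $\pi(t)$ be the left endpoint of the interval containing $t$, and write
$$
f=f\circ\pi+(g-g\circ\pi)+(B-B\circ\pi).
$$
The first term has $J$ steps. The second is bounded by (a). For the third, composition with $\pi$ takes atoms to atoms, so $\|B\circ\pi\|_{U^2}\le\|B\|_{U^2}$. ∎

## 4. Reformulation of the equations

### Local theory

For $\rho$ small in $H^N$, the equation
$$
\phi=S\rho-S(e^\phi-1-\phi) \tag{4.1}
$$
has a small solution in $H^{N+2}$ by contraction. It is unique in $H^2$ by monotonicity. On a small ball of $H^N$, the map $\rho\mapsto\phi$ is Lipschitz from $H^s$ to $H^{s+2}$ for $0\le s\le N$.

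Thus (1.1) is a symmetrizable hyperbolic system with a lower-order source, and the classical local theory [13, 18] applies. It gives a small $\varepsilon_1>0$ with the following properties. Data of $H^N$ norm at most $\varepsilon_1$ have a unique solution in $C([0,1];H^N)$, of comparable norm. Irrotationality is preserved. The difference of two such solutions is bounded in $H^K$ by a constant times the $H^K$ difference of their data.

Apply the last statement to a solution and its rotations, and take difference quotients. This shows that $\Omega(\rho,v,\phi)$ is bounded in $H^K$ locally in time.

In Sections 4–6 we consider a solution on $[0,T]$, with data as in the theorem, that satisfies $\|(\rho,v)(t)\|_{H^N}\le\varepsilon_1$.

### The unknown

We use the density at low frequencies, where the divergence structure matters, and a symmetrizing variable at high frequencies. Define
$$
b(\rho)=\sqrt{\frac{p'(1+\rho)}\kappa}-1,\qquad \tilde z=\int_0^\rho\frac{1+b(s)}{1+s}ds=\rho+\gamma(\rho),\qquad \beta(\rho)=\int_0^\rho b(s)\frac{1+b(s)}{1+s}ds .
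$$
Write $b=b_1\rho+O(\rho^2)$ and $\gamma=\gamma_2\rho^2+O(\rho^3)$. Then $\beta=\frac12b_1\rho^2+O(\rho^3)$, and
$$
\partial_t\tilde z+v\cdot\nabla\tilde z+(1+b)\operatorname{div}v=0,\qquad \frac{\nabla p(n)}n=\kappa\nabla(\tilde z+\beta),\qquad\nabla\beta=b\nabla\tilde z .
$$
Let $\chi$ be a smooth real radial multiplier, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Put $\Pi=1-\chi$ and
$$
z=\chi\rho+\Pi\tilde z=\rho+\Pi\gamma=\tilde z-\chi\gamma,\qquad u=qz+iw=\mathcal U+q\Pi\gamma .
$$
Thus $z=q^{-1}\operatorname{Re}u$ and $v=-\nabla|D|^{-1}\operatorname{Im}u$. From (1.1) and (4.1) we obtain $\partial_tu=i\Lambda u+F$, where
$$
\begin{aligned}
F={}&-q\chi\operatorname{div}(\rho v)-q\Pi(v\cdot\nabla\tilde z+b\operatorname{div}v)\\
&+i|D|\Big(\tfrac12|v|^2+\kappa\beta+(\kappa\chi-S\Pi)\gamma-S(e^\phi-1-\phi)\Big).
\end{aligned} \tag{4.2}
$$
Write $F=Q(u,u)+\mathcal C$, where $Q$ is the symmetric real-bilinear map determined by
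$$
\begin{aligned}
Q(u,u)={}&-q\chi\operatorname{div}(zv)-q\Pi(v\cdot\nabla z+b_1z\operatorname{div}v)\\
&+i|D|\Big(\tfrac12|v|^2+\tfrac12\kappa b_1z^2+\gamma_2(\kappa\chi-S\Pi)(z^2)-\tfrac12S\big((Sz)^2\big)\Big).
\end{aligned} \tag{4.3}
$$
By rotation invariance, $\Omega Q(u,u)=2Q(u,\Omega u)$.

Let $h=\max(\lambda,\mu,\nu)$. Inspection of (4.3) shows that $P_\lambda Q(f_\mu,g_\nu)$ is a sum of boundedly many terms
$$
\lambda_-h_+\;m_0(D)P_\lambda\big[(m_1(D)f_\mu)^{\pm}\,(m_2(D)g_\nu)^{\pm}\big]. \tag{4.4}
$$
Here $m_0,m_1,m_2$ are supported where $|\xi|\approx\lambda,\mu,\nu$ respectively, and satisfy uniform symbol bounds of order zero.

### Remainders

At a fixed time put
$$
A=\sum_\lambda\lambda_+^k\|u_\lambda\|_\infty\lesssim\|u\|_{H^N},\qquad E=\|u\|_{H^N}+\|\Omega u\|_{H^K}.
$$
Write $f=O_m$ if
$$
\|f\|_{W^{k,\infty}}\lesssim A^m\quad\text{and}\quad\|f\|_{H^N}+\|\Omega f\|_{H^K}\lesssim A^{m-1}E.
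$$
The tame product inequality and $k\ge K$ give $O_mO_{m'}=O_{m+m'}$. The operators $\chi,\nabla\chi,\Pi,S$ preserve $O_m$. By Moser's inequality, a smooth function vanishing to order $m$ at $0$ maps $O_1$ to $O_m$.

Clearly $z,v=O_1$. From $\rho=z-\Pi\gamma(\rho)$ and (4.1), absorbing the nonlinear terms since $\varepsilon_1$ is small, we get $\rho,\phi=O_1$. Consequently $\gamma$, $\rho-z$, $\phi-Sz$ and $\tilde b:=b-b_1z$ are all $O_2$.

**Lemma 5.** *Let $j\in\{0,1\}$ and $y=\Omega^ju$. Let $P=\varphi(D/\lambda)$, where $\varphi$ is a fixed smooth real radial function supported in $1/8\le|\xi|\le8$. Then*
$$
P\Omega^jF=1_{\lambda\ge\lambda_0}(-v\cdot\nabla+ib\Lambda)Py+R_\lambda,\qquad \big|\,\|R_\lambda\|\,\big|_j\lesssim AE, \tag{4.5}
$$
$$
P\Omega^j\mathcal C=1_{\lambda\ge\lambda_0}\,i\tilde b\Lambda Py+R'_\lambda,\qquad \big|\,\|R'_\lambda\|\,\big|_j\lesssim A^2E. \tag{4.6}
$$

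*Proof.* We have $|D|=-|D|^{-1}\operatorname{div}\nabla$ and $\nabla(\beta-\frac12b_1z^2)=\tilde b\nabla z+b\nabla\chi\gamma$. Therefore (4.2) and (4.3) give
$$
\begin{aligned}
F&=-q\Pi(v\cdot\nabla z+b\operatorname{div}v)-i\Pi|D|^{-1}\operatorname{div}(v\cdot\nabla v+\kappa b\nabla z)+\textstyle\sum m(D)O_2,\\
\mathcal C&=-q\Pi(\tilde b\operatorname{div}v)-i\kappa\Pi|D|^{-1}\operatorname{div}(\tilde b\nabla z)+\textstyle\sum m(D)O_3 .
\end{aligned}
$$
The sums are finite, and their symbols satisfy $|m|+|\Omega m|\lesssim\min(|\xi|,1)$. Since $\lambda_-\varpi(\lambda)\lesssim1$, these sums are acceptable remainders.

After applying $\Omega^j$, the explicit terms are bounded in $H^{-1}$ by $AE$ and $A^2E$ respectively. They also vanish for $|\xi|\le1$. This settles the case $\lambda<\lambda_0$.

Let $\lambda\ge\lambda_0$. Terms in which $\Omega$ falls on an undifferentiated coefficient $v$, $b$ or $\tilde b$ are acceptable, because
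$$
\|(\Omega a)\nabla f\|_{H^K}\lesssim\|\Omega a\|_{H^K}\|f\|_{W^{K+1,\infty}}.
$$
In the other terms we commute $Pq$ or $P|D|^{-1}\partial_l$ past the coefficient. Call this multiplier $m_\lambda(D)$. Its kernel bound gives
$$
\|[m_\lambda(D),a]\|_{L^2\to L^2}\lesssim\lambda^{-1}\|\nabla a\|_\infty. \tag{4.7}
$$
The commutators are acceptable by the following estimates, with $\ell^2$ taken over $\lambda\ge\lambda_0$:
$$
\begin{aligned}
\|\lambda^N[m_\lambda(D),a]\nabla f\|_{\ell^2L^2}&\lesssim\|a\|_{W^{1,\infty}}\|f\|_{H^N}+\|a\|_{H^N}\|\nabla f\|_\infty,\\
\|\lambda^K[m_\lambda(D),a]\nabla f\|_{\ell^2L^2}&\lesssim\|a\|_{W^{k,\infty}}\|f\|_{H^K}.
\end{aligned}
$$

To prove them, split $a=a^<+a^>$ at frequency $2^{-10}\lambda$. The commutator with $a^<$ and the term $a^>m_\lambda(D)\nabla f$ are both bounded by $C\|\nabla a\|_\infty\sum_{\nu\approx\lambda}\|f_\nu\|$. It remains to bound $m_\lambda(D)(a^>\nabla f)$.

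* For the first estimate, use $\|a^>\|\,\|\nabla f\|_\infty$.
* For the second estimate with $K\ge1$, use $\lambda^{-k}\|a\|_{W^{k,\infty}}\|f\|_{H^1}$.
* For $K=0$, write $a^>\nabla f=\nabla(a^>f)-f\nabla a^>$, which gives $\lambda^{1-k}\|a\|_{W^{k,\infty}}\|f\|$.

After commuting, the main part of $P\Omega^jF$ is
$$
-v\cdot\nabla Py-b\Lambda P\Omega^jw+i\kappa b|D|P\Omega^jz=(-v\cdot\nabla+ib\Lambda)Py-ibS|D|P\Omega^jz.
$$
The last term is acceptable. The computation for $\mathcal C$ is the same, with $\tilde b$ in place of $b$ and no transport term. ∎

## 5. The quadratic interactions

All time norms in Sections 5 and 6 are taken over $[0,T)$, unless a function is defined on $\mathbb R$. Set
$$
d^j_\lambda=\|\Omega^ju_\lambda\|_{L^\infty L^2}+\lambda_+^{-\alpha}\|\Omega^ju_\lambda\|_X,\qquad \varepsilon=\varepsilon(T)=|d^0_\lambda|_0+|d^1_\lambda|_1 .
$$

**Proposition 6.** *If $\varepsilon\le1$, then $\varepsilon\lesssim\varepsilon_0+\varepsilon^{3/2}$.*

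The proof occupies this section and the next.

Put $\theta_\lambda=\lambda_+^{(N-K)/2}$ and $d^*_\lambda=\theta_\lambda d^0_\lambda+\theta_\lambda^{-1}d^1_\lambda$. Then
$$
\|\varpi(\lambda)\lambda_+^{s_*}d^*_\lambda\|_{\ell^2}\le\varepsilon . \tag{5.1}
$$
Since $\theta_\lambda\ge1$, the Sobolev inequality on the circle gives
$$
\sup_{|x|=r}|f(x)|\lesssim\theta_\lambda[f](r)+\theta_\lambda^{-1}[\Omega f](r). \tag{5.2}
$$
By (5.2), (2.5) and transfer,
$$
\|u_\lambda\|_{L^2L^\infty}\lesssim\lambda_-^{1/2}L(\lambda)\lambda_+^{17/10}d^*_\lambda.
$$
Since $s_*\ge k+2$, we may sum in $\lambda$ and obtain
$$
\|A\|_{L^2_t}+\|A\|_{L^\infty_t}+\|E\|_{L^\infty_t}\lesssim\varepsilon . \tag{5.3}
$$
Lemma 5 and Minkowski's inequality now give
$$
\big|\,\|R_\lambda\|_{L^2L^2}\big|_j\lesssim\varepsilon^2,\qquad \big|\,\|R'_\lambda\|_{L^1L^2}\big|_j\lesssim\varepsilon^3. \tag{5.4}
$$

Fix $j\in\{0,1\}$, and write $y=\Omega^ju$ and $d_\lambda=d^j_\lambda$. We have
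$$
P_\lambda\Omega^jQ(u,u)=\sum_{\mu,\nu}c_{\mu\nu}P_\lambda Q(u_\mu,y_\nu).
$$
For $j=1$, all $c_{\mu\nu}$ equal $2$. For $j=0$, by symmetry we take $c_{\mu\nu}=2,1,0$ according as $\mu<\nu$, $\mu=\nu$ or $\mu>\nu$.

We keep only the triples $(\lambda,\mu,\nu)$ that can contribute. In each of them the two largest entries are comparable. Let $\ell$ and $h$ be the smallest and largest entries. Put $M=c\,\ell\,\ell_+^{-2}h_-^2$, with $c$ so small that the phases in Lemma 1 have modulus at least $M$ on these frequencies. Finally, set
$$
e_{\lambda\mu\nu}=\frac{\lambda_-}{h_-}\,h_+^{\alpha}\,\ell_+L(\ell)\,\min(\mu_+,\nu_+)^\alpha\,d^*_\mu d_\nu .
$$

**Lemma 7.** *On $[0,T)$ we have $P_\lambda Q(u_\mu,y_\nu)=G+H$, where $G$ and $H$ are defined on $\mathbb R$, the function $e^{-it\Lambda}H$ has time Fourier support in $\{|\tau|\ge M/2\}$, and*
$$
\|G\|_{L^1L^2}\lesssim h_+^\alpha e_{\lambda\mu\nu},\qquad M^{-1/2}\|H\|_{L^2L^2}\lesssim e_{\lambda\mu\nu}.
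$$

*Proof.* Consider one term (4.4). Let $f=m_1(D)u_\mu$ and $g=m_2(D)y_\nu$, extended by zero. We suppress complex conjugates, which affect neither $[\,\cdot\,]$ nor Lemma 1. Decompose at the scale $M$:
$$
fg=(f^\sharp g+f^\flat g^\sharp)+f^\flat g^\flat .
$$
The bracket defines $G$, and the last term defines $H$. The time frequencies of $e^{-it\Lambda}H$ have the form $\Phi+\tau_1+\tau_2$ with $|\Phi|\ge M$ and $|\tau_i|\le M/4$. This proves the support statement.

To estimate a product at a fixed time, pair it with a function of frequency $\lambda$. Apply (5.2) to the factor of frequency $\mu$, noting that $\Omega m_1(D)=m_1(D)\Omega+(\Omega m_1)(D)$. Then apply Lemma 3, in which we may place the seminorm $Y$ on either input.

For $G$, place $Y$ on the factor without $\sharp$, and measure the other factor in $L^2L^2$. By (3.2),
$$
\|G\|_{L^1L^2}\lesssim\lambda_-h_+\cdot\ell^{1/2}h_+^{1/10}L(\ell)\cdot M^{-1/2}(\mu_+\nu_+)^\alpha d^*_\mu d_\nu .
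$$
For $H$, place $Y$ on the input of lower frequency, and measure the other in $L^\infty L^2$. This gives
$$
\|H\|_{L^2L^2}\lesssim\lambda_-h_+\cdot\ell^{1/2}h_+^{1/10}L(\ell)\cdot\min(\mu_+,\nu_+)^\alpha d^*_\mu d_\nu .
$$
Since $\ell^{1/2}M^{-1/2}\approx\ell_+/h_-$, both bounds follow. ∎

Call a triple *quasilinear* if $\lambda\ge\lambda_0$ and $\mu\le2^{-10}\lambda$, and *semilinear* otherwise. For fixed $\lambda$ define
$$
\mathbf a_\lambda=\sum_{\text{quasilinear}}e_{\lambda\mu\nu},\qquad \mathbf b_\lambda=\sum_{\text{semilinear}}h_+^\alpha e_{\lambda\mu\nu}.
$$

**Lemma 8.** *We have $|\lambda_+^{-\alpha}\mathbf a_\lambda|_j+|\mathbf b_\lambda|_j\lesssim\varepsilon^2$.*

*Proof.* *Case 1: $\mu\le2^{-10}\lambda$.* Here $\nu\approx\lambda$, and
$$
e_{\lambda\mu\nu}\lesssim\lambda_+^\alpha d_\nu\cdot\mu_+^{1+\alpha}L(\mu)d_\mu^*.
$$
By (1.3), (5.1) and Cauchy–Schwarz, $\sum_\mu\mu_+^{1+\alpha}L(\mu)d^*_\mu\lesssim\varepsilon$. This bounds $\mathbf a_\lambda$. It also bounds the semilinear triples in this case, since they have $\lambda<\lambda_0$.

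*Case 2: $\nu\le2^{-10}\lambda$.* Here $\mu\approx\lambda$ and $\mu>\nu$, so $j=1$. As in Case 1,
$$
\sum_\nu h_+^\alpha e_{\lambda\mu\nu}\lesssim\lambda_+^{2\alpha}d^*_\mu\sum_{\nu\le\lambda}\nu_+^{1+\alpha}L(\nu)d^1_\nu\lesssim\varepsilon\,\lambda_+^{2\alpha}\big(1+\lambda_+^{1+\alpha-K}\big)d^*_\mu .
$$
Both $K+2\alpha$ and $1+3\alpha$ are at most $s_*$, so (5.1) gives the required bound.

*Case 3: $\mu,\nu>2^{-10}\lambda$.* Here $\mu\approx\nu\approx h$ and $\ell\approx\lambda$. Also $L(\mu)d^*_\mu\lesssim\varepsilon\mu_+^{-7}$. By (1.3),
$$
\varpi(\lambda)\lambda_+^{s_j}h_+^\alpha e_{\lambda\mu\nu}\lesssim\varepsilon\Big(\frac{\lambda_-}{\nu_-}\Big)^{c_0}\nu_+^{3\alpha-6}\,\varpi(\nu)\nu_+^{s_j}d_\nu\lesssim\varepsilon\Big(\frac\lambda\nu\Big)^{c_0}\varpi(\nu)\nu_+^{s_j}d_\nu .
$$
Young's inequality for the sum over $\nu\gtrsim\lambda$ completes the proof. ∎

We now estimate the $X$ norms. By Duhamel's formula, Lemma 7 and Lemma 4(b), we can write $e^{-it\Lambda}y_\lambda=g+B$ on $[0,T)$, with
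$$
\|B\|_{U^2}\lesssim\mathbf a_\lambda+\mathbf b_\lambda,\qquad \|g'\|_{L^1L^2}\lesssim\lambda_+^\alpha\mathbf a_\lambda+\mathbf b_\lambda+\|P_\lambda\Omega^j\mathcal C\|_{L^1L^2}.
$$
For $\lambda<\lambda_0$ we have $\mathbf a_\lambda=0$, and Lemma 4(a) gives
$$
d_\lambda\lesssim\|y_\lambda(0)\|+\mathbf b_\lambda+\|R'_\lambda\|_{L^1L^2}.
$$
For $\lambda\ge\lambda_0$, (4.6) and (5.3) give
$$
\|P_\lambda\Omega^j\mathcal C\|_{L^1L^2}\lesssim\lambda\varepsilon^2\|y_\lambda\|_{L^\infty L^2}+\|R'_\lambda\|_{L^1L^2}.
$$
Lemma 4(c) with $J=\lceil\lambda^{2\alpha}\rceil$ then yields
$$
d_\lambda\lesssim\|y_\lambda\|_{L^\infty L^2}+\lambda^{-\alpha}\mathbf a_\lambda+\mathbf b_\lambda+\|R'_\lambda\|_{L^1L^2}.
$$
Since $\|u(0)\|_{\mathcal E}\lesssim\varepsilon_0$, Lemma 8 and (5.4) imply
$$
|d_\lambda|_j\lesssim\varepsilon_0+\varepsilon^2+\big|\,1_{\lambda\ge\lambda_0}\|y_\lambda\|_{L^\infty L^2}\big|_j . \tag{5.5}
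$$

## 6. The energy estimate

It remains to bound the last term of (5.5). Let $\lambda\ge\lambda_0$ and $t<T$. We start from
$$
\|y_\lambda(t)\|^2-\|y_\lambda(0)\|^2=2\operatorname{Re}\int_0^t\langle P_\lambda\Omega^jF,y_\lambda\rangle\,dt' . \tag{6.1}
$$
Let $\tilde P$ be a multiplier as in Lemma 5 whose symbol equals $1$ for $\lambda/4\le|\xi|\le4\lambda$. Let $\tilde R_\lambda$ be the corresponding remainder in (4.5). Put
$$
W=\tilde Py,\qquad \mathcal F=\tilde P\Omega^jF,\qquad \tilde d_\lambda=\sum_{\lambda/16\le\nu\le16\lambda}d_\nu .
$$
Then $\partial_tW=i\Lambda W+\mathcal F$ and $\|W\|_{L^\infty L^2}\lesssim\tilde d_\lambda$.

### Cubic and semilinear terms

Since $\tilde b$ is real, (4.7) gives $|\operatorname{Re}\langle i\tilde b\Lambda y_\lambda,y_\lambda\rangle|\lesssim A^2\|y_\lambda\|^2$. By (4.6), the contribution of $\mathcal C$ to (6.1) is therefore
$$
\lesssim\varepsilon^2d_\lambda^2+\|R'_\lambda\|_{L^1L^2}\,d_\lambda . \tag{6.2}
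$$

For a semilinear triple we use Lemma 7. By its time Fourier support, $H$ is orthogonal to $(1_{[0,t)}y_\lambda)^\flat$ in $L^2L^2$. Hence
$$
\Big|\int_0^t\langle G+H,y_\lambda\rangle\,dt'\Big|\lesssim\|G\|_{L^1L^2}\|y_\lambda\|_{L^\infty L^2}+M^{-1/2}\|H\|_{L^2L^2}\|y_\lambda\|_X\lesssim h_+^\alpha e_{\lambda\mu\nu}\,d_\lambda .
$$
All semilinear triples together contribute $O(\mathbf b_\lambda d_\lambda)$.

### Quasilinear terms

What remains is a constant multiple of
$$
\sum_{\mu\le2^{-10}\lambda}\int_0^tI_\mu\,dt',\qquad I_\mu=\operatorname{Re}\langle2P_\lambda^2Q(u_\mu,y),y\rangle .
$$
Let $T_{\mathfrak m}(f,g)$ be the bilinear multiplier with symbol $\mathfrak m(\zeta,\eta)$, where $\zeta$ and $\eta$ are the frequencies of $f$ and $g$. Write $\mathfrak m\in\mathcal S(\Theta)$ if
$$
|\partial_\zeta^a\partial_\eta^{a'}\mathfrak m|\lesssim_{a,a'}\Theta\,\mu^{-|a|}\lambda^{-|a'|}\quad\text{on}\quad\mathcal D=\{\mu/8\le|\zeta|\le8\mu,\ \lambda/8\le|\eta|\le8\lambda\}.
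$$
For every symbol $\mathsf p$ of order one,
$$
\mathsf p(\eta+\zeta)-\mathsf p(\eta)=\int_0^1\zeta\cdot\nabla\mathsf p(\eta+s\zeta)\,ds\in\mathcal S(\mu). \tag{6.3}
$$

*Step 1: symmetrization.* We work modulo symbols in $\mathcal S(\mu)$. In (4.3) we may then discard the terms in which a derivative falls on $u_\mu$. By (6.3), we may also move the outer multipliers onto $y$. Since $\chi$ vanishes at the output frequency, $2Q(u_\mu,y)$ reduces to
$$
(-v_\mu\cdot\nabla+ib_1z_\mu\Lambda)y-i\big[(b_1+2\gamma_2)z_\mu S+(Sz_\mu)S^2\big]|D|q^{-1}\operatorname{Re}y .
$$
The part acting on $\bar y$ has symbols in $\mathcal S(1)$.

The part acting on $y$ is a sum of terms $ia\,\mathsf p(D)y$. Here $a$ is one of the real functions $(v_1)_\mu,(v_2)_\mu,z_\mu,Sz_\mu$, and $\mathsf p$ is a real symbol of order at most one. For such a term,
$$
\operatorname{Re}\langle iP_\lambda^2a\,\mathsf p(D)y,y\rangle=\tfrac12\big\langle i\big(P_\lambda^2a\,\mathsf p(D)-\mathsf p(D)aP_\lambda^2\big)y,y\big\rangle .
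$$
The symbol $\psi^2((\eta+\zeta)/\lambda)\mathsf p(\eta)-\mathsf p(\eta+\zeta)\psi^2(\eta/\lambda)$ belongs to $\mathcal S(\mu)$, by (6.3).

We conclude that
$$
I_\mu=\operatorname{Re}\sum_{\iota,\iota'=\pm}\langle T_{\mathfrak m_{\iota\iota'}}(u_\mu^\iota,W^{\iota'}),W\rangle,\qquad \mathfrak m_{\iota+}\in\mathcal S(\mu),\quad\mathfrak m_{\iota-}\in\mathcal S(\mu_+).
$$
After inserting a cutoff in $\zeta$, these symbols are supported where $\mu/4\le|\zeta|\le4\mu$ and $\lambda/4\le|\eta|,|\eta+\zeta|\le4\lambda$.

*Step 2: the normal form.* Fix the signs, and put
$$
\Phi=\iota\Lambda(\zeta)+\iota'\Lambda(\eta)-\Lambda(\zeta+\eta),\qquad \mathfrak n=\frac{\mathfrak m_{\iota\iota'}}{i\Phi},\qquad \mathcal B=T_{\mathfrak n}(u_\mu^\iota,\cdot).
$$
The equations for $u_\mu$ and $W$ give
$$
\begin{aligned}
\langle T_{\mathfrak m_{\iota\iota'}}(u^\iota_\mu,W^{\iota'}),W\rangle={}&\frac d{dt}\langle\mathcal BW^{\iota'},W\rangle-\langle T_{\mathfrak n}(F_\mu^\iota,W^{\iota'}),W\rangle\\
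&-\langle\mathcal B\mathcal F^{\iota'},W\rangle-\langle\mathcal BW^{\iota'},\mathcal F\rangle .
\end{aligned} \tag{6.4}
$$
In terms of the kernel $\check{\mathfrak n}$,
$$
\mathcal Bf(x)=\iint\check{\mathfrak n}(x',x'')\,u^\iota_\mu(x-x')f(x-x'')\,dx'dx''. \tag{6.5}
$$

If $\iota'=-$, then $\Phi\in\mathcal S(\lambda)$ and $|\Phi|\gtrsim\lambda$. Hence
$$
\|\check{\mathfrak n}\|_{L^1}\lesssim\mu_+/\lambda. \tag{6.6}
$$
If $\iota'=+$, we claim that
$$
\|\check{\mathfrak n}\|_{L^1}\lesssim\mu_+^4,\qquad\big\||x''|\check{\mathfrak n}\big\|_{L^1}\lesssim\mu_+^5/\lambda . \tag{6.7}
$$

To prove the claim, use the variables $(\zeta/\mu,\eta/\lambda)\in\mathbb R^4$ and put $\Psi=\Phi/\mu$. On $\mathcal D$, the function $\Psi$ and its derivatives are bounded by (6.3), and $|\Psi|\gtrsim\mu_+^{-2}$ by Lemma 1.

In these variables $\mathcal D$ contains a neighbourhood of fixed size of the support of $\mathfrak n$, and $\Psi$ does not change sign there. Taylor's formula therefore gives $|\nabla\Psi|\lesssim|\Psi|^{1/2}\lesssim\mu_+|\Psi|$ on that support. Higher derivatives of $\Psi$ are $O(1)$, hence $O(\mu_+^2|\Psi|)$. It follows that $|\partial^a\mathfrak n|\lesssim\mu_+^{2+|a|}$.

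Let $\mathbf x\in\mathbb R^4$ be the dual variable. By Cauchy–Schwarz and Plancherel, the rescaled kernel satisfies
$$
\int\langle\mathbf x/\mu_+\rangle|\check{\mathfrak n}|\,d\mathbf x\le\|\langle\mathbf x/\mu_+\rangle^{-3}\|_{L^2}\,\|\langle\mathbf x/\mu_+\rangle^4\check{\mathfrak n}\|_{L^2}\lesssim\mu_+^2\cdot\mu_+^2 .
$$
Scaling back proves (6.7).

*Step 3: the first two terms of (6.4).* We have $\sum_\mu\mu_+^4\|u_\mu\|_\infty\le A$. So the boundary terms, summed over $\mu$, are $O(\varepsilon\tilde d_\lambda^2)$.

Next, (4.4) and $k\ge5$ give
$$
\sum_\mu\mu_+^4\|P_\mu Q(u,u)\|_\infty\lesssim\sum_{\nu,\nu'}\max(\nu_+,\nu'_+)^5\|u_\nu\|_\infty\|u_{\nu'}\|_\infty\lesssim A^2 .
$$
By (4.6) and Bernstein's inequality, $\|P_\mu\mathcal C\|_\infty\lesssim\mu\,\mu_+^{1-N}A^2E$. Since $N\ge10$, we obtain $\sum_\mu\mu_+^4\|F_\mu\|_\infty\lesssim A^2$. The second term of (6.4), summed and integrated, is thus $O(\varepsilon^2\tilde d_\lambda^2)$.

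*Step 4: the last two terms of (6.4).* We claim that their sum is bounded by
$$
C\mu_+^5\|u_\mu\|_\infty\big(A\|W\|^2+\|\tilde R_\lambda\|\|W\|\big). \tag{6.8}
$$
For $\iota'=-$, this follows from (6.6) and $\|\mathcal F\|\lesssim\lambda A\|W\|+\|\tilde R_\lambda\|$.

Let $\iota'=+$. By (4.5), $\mathcal F-\tilde R_\lambda$ is a sum of three terms $ia\,\mathsf p(D)W$. Here $a$ is real with $\|a\|_{W^{1,\infty}}\lesssim A$, and $\mathsf p$ is a real symbol of order one, cut off to $|\xi|\approx\lambda$. Up to sign, each term contributes $\langle i(\mathcal Ba\mathsf p-\mathsf pa\mathcal B)W,W\rangle$. We have
$$
\mathcal Ba\mathsf p-\mathsf pa\mathcal B=[\mathcal B,a]\mathsf p+a[\mathcal B,\mathsf p]+[a,\mathsf p]\mathcal B .
$$
By (6.5), (6.7) and (4.7), the operator norms satisfy
$$
\begin{aligned}
\|\mathcal B\|&\lesssim\mu_+^4\|u_\mu\|_\infty, &\quad \|[\mathcal B,a]\|&\lesssim\lambda^{-1}\mu_+^5\|u_\mu\|_\infty A,\\
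\|[\mathcal B,\mathsf p]\|&\lesssim\mu_+^4\|\nabla u_\mu\|_\infty, &\quad \|[a,\mathsf p]\|&\lesssim A .
\end{aligned}
$$
Together with $\|\mathsf p(D)\|\lesssim\lambda$, these bounds prove (6.8).

Summing (6.8) over $\mu$ produces another factor $A$. By (5.3), the time integral is then
$$
O\big(\varepsilon^2\tilde d_\lambda^2+\varepsilon\|\tilde R_\lambda\|_{L^2L^2}\tilde d_\lambda\big).
$$

### Conclusion of the proof of Proposition 6

Collecting all contributions to (6.1), we obtain
$$
\|y_\lambda\|^2_{L^\infty L^2}\lesssim\|y_\lambda(0)\|^2+\tilde d_\lambda\Big(\varepsilon\tilde d_\lambda+\mathbf b_\lambda+\|R'_\lambda\|_{L^1L^2}+\varepsilon\|\tilde R_\lambda\|_{L^2L^2}\Big).
$$
Multiply by $\lambda^{2s_j}$ and sum over $\lambda\ge\lambda_0$. Cauchy–Schwarz, Lemma 8 and (5.4) give
$$
\big|\,1_{\lambda\ge\lambda_0}\|y_\lambda\|_{L^\infty L^2}\big|_j^2\lesssim\varepsilon_0^2+\varepsilon^3 .
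$$
Inserting this into (5.5) for $j=0,1$ proves the proposition. ∎

## 7. Proof of the theorem

Let $T^*>0$ be the supremum of those $T$ for which the solution exists on $[0,T]$ with $\|(\rho,v)\|_{H^N}\le\varepsilon_1$.

**Finiteness and continuity of $\varepsilon(T)$.** Let $T<T^*$. By the local theory, $E$ is bounded on $[0,T]$. Lemma 5 does not require $E$ to be small. So (4.5), (4.7), Gronwall's inequality and Lemma 4(a) give
$$
\|y_\lambda\|_{L^\infty L^2}+\lambda_+^{-1}\|y_\lambda\|_X\le C_T\big(\|y_\lambda(0)\|+\|R_\lambda\|_{L^1L^2}\big).
$$
Hence $\varepsilon(T)<\infty$.

Each profile $f=e^{-it\Lambda}y_\lambda$ is Lipschitz in time with values in $L^2$. Its $U^2$ norm on $[0,T)$ equals that of $f(T\,\cdot)$ on $[0,1)$. The map $T\mapsto f(T\,\cdot)$ is continuous into $W^{1,1}([0,1];L^2)$. By Lemma 4(a), each $d_\lambda^j$ is therefore continuous in $T$, with limit at most $2\|y_\lambda(0)\|$ as $T\to0$.

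Each $d^j_\lambda$ is also nondecreasing in $T$. Dominated convergence shows that $\varepsilon(T)$ is continuous and that $\varepsilon(0+)\lesssim\varepsilon_0$.

**Global existence.** For $\bar\varepsilon$ small, Proposition 6 and continuity give $\varepsilon(T)\le C\varepsilon_0$ for all $T<T^*$. Since $\rho,v=O_1$, it follows that $\|(\rho,v)\|_{H^N}\le C'\varepsilon_0$ on $[0,T^*)$. If $\bar\varepsilon$ is small compared with $\varepsilon_1$, the local theory forces $T^*=\infty$. Uniqueness also follows from the local theory.

Since $\gamma=O_2$, and $\varpi=1$ on the support of $\Pi$,
$$
\|u(t)-\mathcal U(t)\|_{\mathcal E}=\|q\Pi\gamma\|_{\mathcal E}\lesssim A(t)E(t). \tag{7.1}
$$
The bounds in the theorem now follow from $\varepsilon(T)\lesssim\varepsilon_0$, (5.3) and $\|(\rho,v)\|_{W^{5,\infty}}\lesssim A$.

**Scattering.** For each $\lambda$ and $j$, the $U^2$ norm of $e^{-it\Lambda}\Omega^ju_\lambda$ on $[0,T)$ is bounded uniformly in $T$. By the second inequality in (3.1), this function converges in $L^2$ as $t\to\infty$. Moreover,
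$$
\sum_{j=0}^1\sum_\lambda\varpi(\lambda)^2\lambda_+^{2s_j}\sup_{t\ge0}\|\Omega^ju_\lambda(t)\|^2\lesssim\varepsilon_0^2 .
$$
By dominated convergence, $e^{-it\Lambda}u(t)$ converges in $\mathcal E$ to some $\mathcal U_+$.

Finally, each function $t\mapsto\|u_\lambda(t)\|_\infty$ is Lipschitz and square integrable on $[0,\infty)$, so it tends to zero. Since $\lambda_+^k\|u_\lambda\|_\infty\lesssim\varepsilon_0\lambda\lambda_+^{k-N}$ is summable in $\lambda$, we get $A(t)\to0$. By (7.1), $e^{-it\Lambda}\mathcal U(t)\to\mathcal U_+$ in $\mathcal E$. ∎

*Remark.* The proof uses both the angular derivative and the low-frequency weight in an essential way. I do not know whether either can be removed. For related sharp spherically averaged Strichartz estimates in the Schrödinger case, see [4].

## References

1. H. Cui, *The global well-posedness of the Euler–Poisson system for ions in 2D*, arXiv preprint, October 2025.
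2. L. Ertzbischoff, C. Jurja, K. Widmayer, *Global dynamics in the 3D pressureless Euler–Poisson system for ions*, arXiv:2606.19177.
3. Z. Guo, Z. Hani, K. Nakanishi, *Scattering for the 3D Gross–Pitaevskii equation*, Comm. Math. Phys. 359 (2018).
4. Z. Guo, *Sharp spherically averaged Strichartz estimates for the Schrödinger equation*, arXiv:1406.2525.
5. Y. Guo, B. Pausader, *Global smooth ion dynamics in the Euler–Poisson system*, Comm. Math. Phys. 303 (2011), 89–125.
6. Z. Guo, S. Lee, K. Nakanishi, C. Wang, *Generalized Strichartz estimates and scattering for 3D Zakharov system*, arXiv:1305.2990.
7. Z. Guo, K. Nakanishi, *Small energy scattering for the Zakharov system with radial symmetry*, arXiv:1203.3959.
8. M. Hadac, S. Herr, H. Koch, *Well-posedness and scattering for the KP-II equation in a critical space*, Ann. Inst. H. Poincaré Anal. Non Linéaire 26 (2009).
9. J. Hunter, M. Ifrim, D. Tataru, T. K. Wong, *Long time solutions for a Burgers–Hilbert equation via a modified energy method*, Proc. Amer. Math. Soc. 143 (2015).
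10. M. Ifrim, B. Pineau, D. Tataru, *Rough global solutions for 3D gravity waves with nonlocalized data*, arXiv:2611.36584.
11. M. Ifrim, D. Tataru, *Global solutions for cubic quasilinear Schrödinger flows in two and higher dimensions*, arXiv:2404.09970.
12. A. Ionescu, B. Pausader, *The Euler–Poisson system in 2D: global stability of the constant equilibrium solution*, Int. Math. Res. Not. (2013), 761–826.
13. T. Kato, *The Cauchy problem for quasi-linear symmetric hyperbolic systems*, Arch. Rational Mech. Anal. 58 (1975).
14. M. Keel, H. Smith, C. Sogge, *Almost global existence for some semilinear wave equations*, J. Anal. Math. 87 (2002).
15. H. Koch, D. Tataru, *Dispersive estimates for principally normal pseudodifferential operators*, Comm. Pure Appl. Math. 58 (2005).
16. H. Koch, N. Tzvetkov, *On the local well-posedness of the Benjamin–Ono equation in $H^s(\mathbb R)$*, Int. Math. Res. Not. (2003).
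17. D. Li, Y. Wu, *The Cauchy problem for the two dimensional Euler–Poisson system*, J. Eur. Math. Soc. 16 (2014), 2211–2266.
18. A. Majda, *Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables*, Springer, 1984.
19. J. Shatah, *Normal forms and quadratic nonlinear Klein–Gordon equations*, Comm. Pure Appl. Math. 38 (1985).
20. T. Tao, *Spherically averaged endpoint Strichartz estimates for the two-dimensional Schrödinger equation*, arXiv:math/9811168.
21. F. Zheng, *Long-term regularity of 3D gravity water waves*, Comm. Pure Appl. Math. 75 (2022).
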